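\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{closedrepeat}{Theorem \ref{closed}}

\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\HH}{{\bf H}^{n+1}}
\newcommand{\C}{\mathcal C}
\newcommand{\W}{\mathcal W}
\newcommand{\V}{\mathcal V}
\newcommand{\OO}{\mathcal O}
\newcommand{\Hb}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\SO}{\operatorname{SO}}

\title{All flat manifolds have a multiple that bounds geometrically}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every closed flat $n$-manifold $B$ we construct a non-compact finite volume hyperbolic $(n+1)$-manifold in which every cusp has cross-section $B$. The same construction gives cocompact lattices in $\SO(n+1,1;\Q)$ for all $n\geq 2$.
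\end{abstract}

\section{Introduction}

In this paper a \emph{flat $n$-manifold} is a closed connected manifold locally isometric to ${\bf E}^n$, and a \emph{hyperbolic manifold} is complete and of finite volume. Hamrick and Royster \cite{HR} proved that every flat manifold is the boundary of a compact manifold.

Truncating the cusps of a hyperbolic manifold leaves a compact manifold with flat boundary, and Farrell and Zdravkovska \cite{FZ} asked whether every flat manifold is the whole boundary of such a truncation. Long and Reid \cite{LR1} found that for oriented manifolds the $\eta$-invariant, taken modulo $\Z$, is an obstruction. They also showed \cite{LR2} that any flat manifold $B$ is the cross-section of \emph{some} cusp of an arithmetic orbifold, and McReynolds \cite{Mc} replaced the orbifold by a manifold. These constructions say nothing about the remaining cusps, so they do not exhibit $B$, or any number of copies of $B$, as a boundary. This leaves the following form of the problem.

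\medskip
\noindent{\bf Question.} Given a flat $n$-manifold $B$, is there a non-compact hyperbolic $(n+1)$-manifold \emph{all} of whose cusps have cross-section $B$?
\medskip

Call a flat metric \emph{rational} if, after scaling, the inner products in its translation lattice are rational. Rational metrics are dense among the flat metrics on $B$. Our main result is:

\begin{theorem}\label{main}
Let $n\geq 2$ and let $B$ be any flat $n$-manifold, equipped with any rational flat metric. There is a connected non-compact hyperbolic $(n+1)$-manifold $M$ in which the cross-section of every cusp is similar to $B$. If $B$ is oriented, then $M$ can be chosen oriented and so that all these similarities preserve orientation.
\end{theorem}

The Question has a positive answer for the torus, since all cusps become toral in a finite cover \cite{MRS}. For $n=3$, Kolpakov and Martelli \cite{KM} built manifolds with a single toral cusp, Ferrari, Kolpakov and Slavich \cite{FKS} answered the Question for the Hantzsche--Wendt manifold, and Rizzi \cite{Ri} and Chen and Rizzi \cite{CR} completed the answer for flat $3$-manifolds, with an isometry group that is even transitive on the cusps. These examples are assembled from finite volume Coxeter polytopes, which do not exist in high dimensions. For general $n$, McCoy and Sell \cite{MS} have determined the arithmetic commensurability classes in which $B$ occurs as one of the cusps.

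The main ingredient in the proof is a way of removing cusps from an arithmetic manifold while keeping the curvature constant. When it is applied to all of the cusps it gives:

\begin{theorem}\label{closed}
Let $n\geq 2$ and let $f$ be a quadratic form over $\Q$ of signature $(n+1,1)$. Then $\SO(f;\Q)$ contains the fundamental group of a closed hyperbolic $(n+1)$-manifold.
\end{theorem}

For $n\geq 3$ the form is isotropic, so no arithmetic subgroup of $\SO(f;\Q)$ is cocompact. We know of no earlier examples in high dimensions.

Unlike the gluings of Gromov and Piatetski-Shapiro \cite{GPS}, ours are along hypersurfaces that are not totally geodesic. We pass totally geodesic hypersurfaces through the unwanted cusps in enough directions to cut each cross-section into bounded cells. If they are sparse, their union thickens to convex \emph{bodies} which contain those cusps and have compact boundary. We delete the bodies. To close up what is left, we drill out of its interior further compact pieces, whose total boundary is isometric to that of the bodies but is seen from the other side. This requires the same bodies to sit in arithmetic manifolds with two very different densities. That is possible because $\SO(f;\Q)$ preserves no probability measure on the $p$-adic quadric $f=0$. (Compare Emery's homological treatment of cusps in \cite{Em}.) Theorem \ref{main} then follows from a separability argument which keeps the cusps of type $B$ intact in all the finite covers that are needed.

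We have no control over the number of cusps of $M$, so the one-cusped question of \cite{FZ} is not settled here. By \cite{LR1}, the oriented statement in Theorem \ref{main} would be false with a single cusp.

\section{Preliminaries}

\subsection{Quadratic forms and crystallographic groups}

Let $q$ be a positive definite integral bilinear form on $\Z^n$. Extend it to a form $(\ ,\ )$ on
$$L=\Z^n\oplus\Z\xi\oplus\Z\eta,$$
where $\xi,\eta$ are isotropic, orthogonal to $\Z^n$, and $(\xi,\eta)=-1$. Put $f(v)=(v,v)$. Every isotropic rational form of signature $(n+1,1)$ is equivalent over $\Q$ to such an $f$. We take $\HH$ to be the sheet of $f=-1$ on the side of $\xi$ and $\eta$.

Let $G$ be the group of rational isometries of $f$ which preserve $\HH$ and its orientation. When $B$ is non-orientable we drop the condition on orientation. Let $\Lambda_0$ be the stabilizer of $L$ in $G$, and $\Lambda(N)$ its principal congruence subgroups. The group $\Lambda_0$ has finite covolume and is commensurated by $G$. The letter $\Lambda$ always denotes a subgroup of finite index in $\Lambda_0$, and \emph{periodic} means invariant under some $\Lambda$. For $u\in\Q^n$ we have the translation
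\begin{equation}\label{transl}
\tau_u:\quad \xi\mapsto\xi,\qquad w\mapsto w+(w,u)\xi\ \ (w\in\Q^n),\qquad \eta\mapsto\eta+u+\tfrac12(u,u)\xi ,
\end{equation}
which lies in $\Lambda_0$ if $u\in2\Z^n$.

The set $\C$ of \emph{cusp points} is the set of rational isotropic lines, and $G$ is transitive on it. We represent $x\in\C$ by its primitive vector on the side of $\HH$. Placing $x$ at infinity gives an upper half-space model $E_x\times(0,\infty)$, in which $y$ has height $1/|(y,x)|$ and the Euclidean space $E_x$ has the metric of the horosphere of height $1$. Let $\Hb_x(h)$ be the horoball of height at least $h$. The horoballs $\Hb_x(10)$ are more than $3$ apart. If $g\in G$ and $gx=\lambda x'$ with $x,x'$ primitive, then $g$ induces a similarity $E_x\to E_{x'}$ of ratio $\lambda$.

Now let $B$ have a rational metric, and let $q$ be a multiple of the form on its translation lattice. For a suitable origin the translation parts of $\pi_1B$ are rational, and after a dilation they lie in $2\Z^n$. By (\ref{transl}) we recover the embedding of \cite{LR2}:

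\begin{lemma}\label{embed}
There are Bieberbach groups $\Gamma^a<\Stab_{\Lambda_0}(\xi)$, $a=1,2,\dots$, such that $E_\xi/\Gamma^1$ is similar to $B$ and $\Gamma^a$ is the conjugate of $\Gamma^1$ by a dilation of ratio $a$.\qed
\end{lemma}

\subsection{Convex sets and walls}

Two closed convex sets in $\HH$ are \emph{adjacent} if the distance between them is zero. A \emph{clique} is a collection of pairwise adjacent sets. A graph is \emph{chordal} if it has no induced cycle of length at least $4$. The next lemma is of a familiar kind; compare \cite{BC}.

\begin{lemma}\label{far}
There are constants $c,R_1>0$, depending only on $n$, with these properties.
\begin{enumerate}
\item[(a)] Every finite clique has a point within $c$ of all its members.
\item[(b)] Suppose that any two members of a collection of closed convex sets either meet or are more than $R_1$ apart. Then its intersection graph is chordal, and the closed convex hull of the union of a connected subcollection lies within $c$ of that union.
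\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix a point $o$. Let $O$ be the member farthest from $o$, and $y$ its nearest point to $o$. Given another member $O'$, take $z\in O$ within $1$ of $O'$. The segment $[o,z]$ passes uniformly close to $y$, and it stays uniformly close to $O'$ after time $d(o,O')\leq d(o,y)$. So $y$ is uniformly close to $O'$.

(b) Let $(Z_i)$ be an induced path, or an induced cycle of length at least $4$ traversed periodically. Choose $y_i\in Z_i\cap Z_{i+1}$ (and arbitrary points in the two end sets of a path), so that $[y_{i-1},y_i]\subset Z_i$. The two segments at $y_i$ stay within a universal $\delta$ of each other for a length equal to the Gromov product $(y_{i-1}\cdot y_{i+1})_{y_i}$. Cut off these portions and insert a segment of length at most $\delta$. Since $d(Z_{i-1},Z_{i+1})>R_1$, each inner segment retains length at least $R_1-2\delta$. The new path is an $(R_1-2\delta)$-local $(1,\delta)$-quasigeodesic, hence a uniform quasigeodesic when $R_1$ is large. This rules out the cycle. It also shows that connected unions are uniformly quasiconvex, and so uniformly close to their hulls.
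\end{proof}

Put $\rho=2c+1$ and $R=R_1+2\rho+2$. A collection is \emph{$r$-separated} if any two members are adjacent or more than $r$ apart, and \emph{separated} if it is $R$-separated.

A \emph{wall} is a primitive $v\in L$ with $f(v)>0$, which we identify with the co-oriented hyperplane $v^\perp$. Two walls are adjacent exactly when they meet or pass through a common cusp point. If $v$ does not pass through $x$, it stays at height at most $\sqrt{f(v)}$ over $E_x$. An \emph{arrangement} is a finite disjoint union of $\Lambda$-orbits of walls; a wall may occur more than once. Arrangements are locally finite.

A \emph{layer} is an arrangement of pairwise disjoint walls in which walls through a common cusp point have the same co-orientation there. The walls of a layer through $x$, if there are any, form a bi-infinite sequence of parallel hyperplanes in $E_x$, called a \emph{stack}. The graph dual to a layer is a tree. So we may number the complementary regions by integers which increase by $1$ across each wall, and define the \emph{level} of a wall to be the number on its negative side. Levels are consecutive along each stack, and a group preserving the layer shifts them by a homomorphism to $\Z$. (This is the homomorphism used by Millson \cite{Mil}.) An \emph{$\ell$-thinning} of a layer is a periodic subset containing exactly every $\ell$-th wall of each stack. Each residue class of levels modulo $\ell$ is an example.

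A \emph{pattern} is an arrangement divided into finitely many layers, such that every wall passes through a cusp point, and the walls through any $x\in\C$ are either absent or have normals spanning $E_x$. The points $x$ of the second kind form the \emph{support}. At such a point the walls cut $E_x$ into compact \emph{cells}. A \emph{chamber} is the closure of a component of the complement of the walls in $\HH$. An $\ell$-thinning of a pattern consists of an $\ell$-thinning of each layer; it has the same support. The group $G$ acts on patterns.

A \emph{system} $\OO$ is an arrangement, possibly together with all the chambers of one pattern with support $\C$. Write $\OO_x$ for the set of members containing a ray to $x$. The chambers in $\OO_x$ correspond to the cells in $E_x$, and each lies vertically over its cell. Systems have the following properties.
\begin{enumerate}
\item[(S1)] Given $r$, for large $h$ any member within $r$ of $\Hb_x(h)$ belongs to $\OO_x$.
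\item[(S2)] Given $j$, for large $h$ and $\OO_x\neq\emptyset$, every point of $\Hb_x(h)$ is within $c$ of $j$ members of $\OO_x$.
\item[(S3)] There is $k$ such that any clique with more than $k$ members lies in $\OO_x$ for exactly one $x$.
\end{enumerate}
The first follows from the height bound above, and the second from periodicity in $E_x$. For the third, take the point given by Lemma \ref{far}(a). If it is in a high horoball, use (S1). If not, it lies in a set which is compact modulo $\Lambda$, and the clique has bounded size. The size of $\OO_x\cap\OO_y$ is bounded for $x\neq y$ as well, since its members contain the geodesic from $x$ to $y$. The argument also shows that the cliques lying in no $\OO_x$ form finitely many orbits.

\subsection{Separability and hyperbolic orbifolds}\label{sepsec}

We use two results about word hyperbolic groups.

\begin{theorem}[{\cite[Theorem 1.4]{BW}}]\label{bw}
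Let $\Phi$ be a hyperbolic group. Suppose that any two points of $\partial\Phi$ lie in different components of $\partial\Phi\setminus\partial H$ for some quasiconvex codimension-one subgroup $H$. Then $\Phi$ acts properly and cocompactly on a CAT(0) cube complex.
\end{theorem}

\begin{theorem}\label{special}
Let $\Phi$ be a quasiconvex subgroup of a hyperbolic group which acts properly and cocompactly on a CAT(0) cube complex.
\begin{enumerate}
\item[(a)] $\Phi$ is virtually special, and in particular virtually torsion-free \cite{Ag,HW}.
\item[(b)] Quasiconvex subgroups of $\Phi$, and their double cosets, are closed in the profinite topology \cite{HW,Mi}.
\item[(c)] Let $H_1,\dots,H_r$ be an almost malnormal collection of quasiconvex subgroups of $\Phi$. There are finite index subgroups $\dot H_i<H_i$ such that, for any finite index normal subgroups $J_i\lhd H_i$ with $J_i<\dot H_i$, some finite index normal subgroup of $\Phi$ meets each $H_i$ in exactly $J_i$.
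\end{enumerate}
\end{theorem}

Part (c) is the consequence of Wise's Malnormal Special Quotient Theorem \cite{Wi} given in \cite[Theorem 1.4]{Sh}.

We need finite covers in which certain cusps are never unwrapped. Fix a $\Lambda_0$-invariant arrangement $\W$ without repetitions, and a number $d_0$, such that:
\begin{enumerate}
\item[(W1)] for each $x\in\C$ the normals of the walls in $\W_x$ span $E_x$;
\item[(W2)] each unit geodesic segment outside the horoballs $\Hb_x(10)$ is crossed transversally by $n+2$ walls of $\W$ which generate a subgroup of index at most $d_0$ in $L$.
\end{enumerate}
This is possible by compactness and the density of rational hyperplanes, as in \cite{BHW}. Let $k_0$ be the constant of (S3) for $\W$. Choose $h_0\geq 20$ so that, for $\W$ and the height $h_0/2$, (S1) holds with $r=R$ and (S2) holds with $j=k_0+1$.

We recall the coning construction of \cite{MoS,FM}. Fix a function $\varphi$ on $[0,2]$ which equals $\lambda\sinh t$ near $0$ for a small $\lambda$, equals $e^{t-2}$ near $2$, and has $\varphi',\varphi''>0$ for $t>0$. A cusp bounded by a flat manifold $F$ can be replaced by the cone $dt^2+\varphi(t)^2g_F$. Call $F$ \emph{large} if its systole is at least $2\pi/\lambda$. Then the link of the cone point is CAT(1), and the cone is locally CAT$(-\epsilon)$ for some $\epsilon>0$. The cone on a totally geodesic submanifold of $F$ with an embedded tubular neighbourhood of radius $\pi/\lambda$ is locally convex.

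Let $e\in\C$, and let $\Gamma<\Stab_{\Lambda_0}(e)$ be a Bieberbach group with $\partial\Hb_e(h_0)/\Gamma$ large. Let $N>d_0|\det f|$ be so divisible that $\Stab_{\Lambda(N)}(e)<\Gamma$, and put
$$\Lambda_1=\Gamma\cdot\Lambda(N).$$
The stabilizer of $e$ in $\Lambda_1$ is $\Gamma$. For $x\in\Lambda_1e$ write $\Gamma_x$ for the corresponding conjugate. Given $\Sigma\subset\Lambda_1e$, a finite index subgroup of $\Lambda_1$ is \emph{admissible} if it preserves $\Sigma$ and contains $\Gamma_x$ for all $x\in\Sigma$. If such a subgroup exists we call $\Sigma$ a \emph{reserved set}, and the $\Hb_x(h_0)$ with $x\in\Sigma$ \emph{reserved horoballs}. When no reserved set is mentioned we take $\Sigma=\emptyset$, with any choice of $e,\Gamma,N$. Then every finite index subgroup of $\Lambda_1$ is admissible.

Let $\Lambda$ be admissible. Choose a large $h\geq h_0$ and then a large integer $m$. For $x\in\Sigma$ put $\Hb_x=\Hb_x(h_0)$ and $\Theta_x=\Gamma_x$. For other $x$ put $\Hb_x=\Hb_x(h)$ and $\Theta_x=2mT_x$, where $T_x$ is the translation subgroup of $\Lambda_x=\Stab_\Lambda(x)$. In $\HH/\Lambda$, replace each cusp by the quotient, under the finite group $\Lambda_x/\Theta_x$, of the cone on the large manifold $\partial\Hb_x/\Theta_x$. The result is a compact negatively curved orbispace, so it is developable \cite[III.$\mathcal G$.2.15]{BH}. Its fundamental group
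$$\bar\Lambda=\Lambda/\langle\Theta_x: x\in\C\rangle$$
acts properly and cocompactly on a CAT$(-\epsilon)$ space $X$, and finite subgroups of $\Lambda$ inject into it. Finite index subgroups of $\bar\Lambda$ have admissible preimages.

Let $U\subset\HH$ be a closed convex set preserved by $H<\Lambda$. Call $(U,H)$ \emph{tame} if, for large $h$, each $\Hb_x$ either misses $U$, or lies in the interior of $U$ with $\Lambda_x<H$, and if $H$ is cocompact on $U$ minus the open horoballs. Coning off $U/H$ then gives a local isometry into the orbispace. By \cite[II.4.14]{BH} its universal cover embeds as a convex set $\bar U\subset X$. Thus the kernel of $H\to\bar\Lambda$ is generated by the $\Theta_x$ with $\Hb_x\subset U$, and the image $\bar H$ is quasiconvex. In the same way, for large $h$ and $m$, a wall $W$ missing the reserved horoballs gives a convex set $\bar W\subset X$ with cocompact stabilizer. It meets a cone, if at all, in the cone on one co-oriented subtorus.

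\begin{lemma}\label{cube}
For large $m$, the group $\bar\Lambda$ acts properly and cocompactly on a CAT(0) cube complex.
\end{lemma}

\begin{proof}
Let $\W'$ consist of the $v\in\W$ with $(v,e)\not\equiv0 \pmod N$. Since $\Lambda_1$ fixes $e$ modulo $N$, this set is $\Lambda$-invariant and its walls pass through no point of $\Lambda_1e$. So they miss the reserved horoballs. As $N>d_0|\det f|$, at least one of the $n+2$ walls in (W2) is in $\W'$.

A single subtorus does not separate the link of a cone point, so we pair subtori antipodally, as is done for walls in \cite{Wi}. For $W\in\W'_x$ the orbit $T_xW$ gives $2m$ equally spaced subtori in $E_x/\Theta_x$, and we pair each with the one $m$ steps away. A pair separates the link into two components, and has a wide tubular neighbourhood when $m$ is large. Join coned-off walls of $\W'$ at the cone points according to this pairing. This gives a local isometry of a compact orbispace, and so a family of convex sets $Z\subset X$ with cocompact stabilizers. Each $Z$ has two sides locally. Since $X$ is simply connected, $Z$ separates these sides.

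The regions of $X$ coming from the $\Hb_x(10)$ are bounded and more than $3$ apart. So every geodesic line in $X$ has a unit segment outside them, and crosses some $Z$ transversally. By convexity its two ends diverge from $Z$ on opposite sides. Now apply Theorem \ref{bw} to the side-preserving stabilizers of the sets $Z$.
\end{proof}

\begin{lemma}\label{sep}
Let $\Lambda$ be admissible. In each of the following situations there is a torsion-free admissible $\Lambda'\lhd\Lambda$ with the stated property.
\begin{enumerate}
\item[(a)] $(U,H)$ is tame, and $H_1\lhd H$ has finite index and contains $\Gamma_x$ for every reserved horoball $\Hb_x\subset U$. Then $\Lambda'\cap H<H_1$.
\item[(b)] $W$ is a wall missing the reserved horoballs. Then $\Lambda'W$ is a layer.
\item[(c)] $W,W'$ are non-adjacent walls which, together with their common perpendicular, miss the reserved horoballs. Then $W$ is adjacent to no wall of $\Lambda'W'$.
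\end{enumerate}
\end{lemma}

\begin{proof}
We take $\Lambda'$ to be the preimage of a torsion-free normal subgroup of finite index in $\bar\Lambda$, chosen by Theorem \ref{special}(a),(b).

(a) Take $m$ so divisible that $\Theta_x<H_1$ whenever $\Hb_x\subset U$. Then $H_1$ contains the kernel of $H\to\bar H$, and we separate $\bar H_1$ from its finitely many other cosets in $\bar H$.

(b) Let $H$ be the stabilizer in $\bar\Lambda$ of the co-oriented set $\bar W$. The $\gamma\notin H$ with $\gamma\bar W\cap\bar W\neq\emptyset$ form finitely many double cosets of $H$, and we choose a subgroup missing them. Adjacent walls have intersecting images in $X$. So a wall of $\Lambda'W$ adjacent to $W$ has the same co-oriented image as $W$. Since $\bar W$ is embedded, that wall is $W$ or a translate of $W$ by $\Theta_x$ for some $x$ on $W$.

(c) Take $h$ so large that the common perpendicular misses all the $\Hb_x$. It is then a geodesic of $X$ orthogonal to $\bar W$ and $\bar W'$, so these sets are disjoint. The $\gamma$ with $\gamma\bar W'\cap\bar W\neq\emptyset$ form finitely many double cosets, none containing $1$, and we choose a subgroup missing them.
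\end{proof}

By (b) with $\Sigma=\emptyset$, every arrangement can be divided into finitely many layers.

\subsection{A technical lemma}

A \emph{law} on a set is a probability measure on its subsets, with finite support and rational weights. The subsets in the support are its \emph{states}. Laws restrict to subsets by intersection. Vorob'ev \cite{Vo} showed that compatible measures on the cliques of a finite chordal graph have a common extension. We need a periodic version, which we obtain by counting as in Leighton's covering theorem \cite{Le}.

\begin{lemma}\label{select}
Let $\Lambda$ be admissible and let $\OO$ be a separated $\Lambda$-invariant system. Suppose that every clique $Q\subset\OO$ carries a law $\mu_Q$, compatibly with restriction and with the action of $\Lambda$. Assume one of the following:
\begin{enumerate}
\item[(i)] $\Sigma=\emptyset$ and $\Lambda<\Lambda(3)$;
\item[(ii)] $\OO\subset\W$, $\OO_x=\W_x$ for all $x\in\Sigma$, and every state of every $\mu_Q$ is the intersection of $Q$ with a $\Lambda$-invariant set.
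\end{enumerate}
Then there is a law on $\OO$ which restricts to every $\mu_Q$, and whose states are invariant under an admissible subgroup.
\end{lemma}

\begin{proof}
First, an element of $\Lambda$ preserving a finite clique fixes all its states. This is clear in case (ii). In case (i), an element of $\Lambda(3)$ permuting finitely many vectors of $L$ fixes them, by Minkowski's lemma. So it fixes the walls of the clique. It also fixes the finitely many walls which separate two chambers of the clique, and hence it fixes those chambers.

For a finite clique $s$ let $Z_s$ be the set of points within $c$ of all members of $s$. It is convex and non-empty. If $s\cup s'$ is a clique then $Z_s$ meets $Z_{s'}$, and otherwise they are more than $R-2c>R_1$ apart. So Lemma \ref{far}(b) applies to these sets.

Let $k$ be as in (S3), with $k=k_0$ in case (ii), and let $1\leq j\leq k+1$. Form a graph on the cliques of size $j$ by joining $s$ to $s'$ when $s\cup s'$ is a clique. It is chordal. Call its components \emph{$j$-blocks}, and for a $j$-block $K$ let $|K|\subset\OO$ be the union of its cliques.

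Let $U_K$ be the closed convex hull of $\bigcup_{s\in K}Z_s$. It lies within $c$ of this union. So for fixed $j$ the sets $U_K$ are disjoint and locally finite. If $U_K$ meets $\Hb_x$, then by (S1) some $s\in K$ lies in $\OO_x$. In that case all $j$-element subsets of $\OO_x$ are in $K$, so $\Lambda_x$ preserves $K$, and by (S2) $\Hb_x$ lies in the interior of $U_K$. It follows that there are finitely many orbits of $j$-blocks, and that each $(U_K,\Stab_\Lambda(K))$ is tame.

\medskip
\noindent{\bf Claim.} There is an equivariant choice of laws $\mu_K$ on the sets $|K|$ such that $\mu_K$ restricts to $\mu_Q$ whenever the clique $Q$ contains a member of $K$, and such that $\Gamma_x$ fixes the states of $\mu_K$ whenever $x\in\Sigma$ and $\Hb_x\subset U_K$.
\medskip

We use downward induction on $j$. If $j=k+1$ then $|K|=\OO_x$ for some $x$, and we take the given law. Now let $K$ be a $j$-block with $j\leq k$. Colour each edge $ss'$ of $K$ by the $(j+1)$-block which contains the $(j+1)$-element subsets of $s\cup s'$. The edges of any one colour form a connected subgraph. Triangles are monochromatic, so by chordality all simple cycles are monochromatic.

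Let $T$ be the bipartite graph in which each $s\in K$ is joined to the colours of the edges at $s$. It is connected, and we check that it is a tree. A shortest cycle in $T$, passing through $s$ say, would give a closed walk in $K$ which leaves $s$ along one colour, returns along another, and avoids $s$ in between. Its first and last edges would lie on a simple cycle, which is impossible.

Each vertex of $T$ carries a subset of $\OO$, namely $s$ or $|K'|$, and a law on that subset. We show that the vertices whose subset contains a given $O\in\OO$ span a subtree. Any such vertex $K'$ is joined to a clique containing $O$. So it is enough to consider a shortest path $s_0,\dots,s_r$ in $K$ with $O\in s_0\cap s_r$. The set $Z_{\{O\}}$ meets $Z_{s_0}$ and $Z_{s_r}$, and so by chordality it meets every $Z_{s_i}$. Hence $s_i\cup s_{i+1}\cup\{O\}$ is a clique, and $O\in|K'|$ for each colour $K'$ on the path. If $O\notin s_i$, then the colours on the two sides of $s_i$ both contain $s_i\cup\{O\}$, and they are equal. This gives the required path in $T$. Consequently, any choice of states at the vertices of $T$ which agree along edges defines a subset of $|K|$.

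By induction and Lemma \ref{sep}(a), there is an admissible $\Lambda'\lhd\Lambda$ such that $\Stab_{\Lambda'}(K')$ fixes the states of $\mu_{K'}$, for every $(j+1)$-block $K'$. Put $H=\Stab_{\Lambda'}(K)$. Vertex stabilizers in $H$ fix states, so states are well defined at the vertices of $T/H$. Let $D$ be a common denominator of the weights. At each vertex of $T/H$ write the law as the uniform distribution on a list of $D$ states. For each edge $sK'$, choose a bijection between the two lists which matches each state on $|K'|$ with its restriction to $s$. This exists because $\mu_{K'}$ restricts to $\mu_s$.

These bijections define a $D$-fold cover of $T/H$. Its pullback to $T$ consists of $D$ copies of $T$, and each copy defines a subset of $|K|$. The group $H$ permutes the copies, and an element which fixes a vertex of $T$ fixes every copy. This applies to the groups $\Gamma_x$ in the Claim, since $\Gamma_x$ fixes the $(j+1)$-block determined by $\OO_x$. Let $\mu_K$ be the uniform distribution on the $D$ subsets, averaged over $\Stab_\Lambda(K)/H$. Doing this for one $K$ in each orbit proves the Claim.

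The $1$-blocks partition $\OO$, and every clique lies in one of them. Choose $\Lambda'$ and $D$ as above for the $1$-blocks, and list $D$ states for one block in each $\Lambda'$-orbit. For each $i$, the $\Lambda'$-translates of the $i$-th states form a $\Lambda'$-invariant subset of $\OO$. The uniform distribution on these $D$ subsets is the required law.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{closed}}

We first thin patterns until they can be thickened, and then describe the gluing. Theorem \ref{closed} is proved in \S\ref{surplussec} and Theorem \ref{main} in \S\ref{mainsec}.

\subsection{Thinning}

\begin{lemma}\label{gap}
Given $r$ and finitely many patterns, there are an integer $\ell$ and $\ell$-thinnings of the patterns whose disjoint union is $r$-separated. If $r=R$, the walls belong to $\W$ and pass through no point of $\Sigma$, and the layers are invariant under an admissible subgroup, then the thinned layers can be taken invariant under an admissible subgroup.
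\end{lemma}

\begin{proof}
Let $\Lambda$ preserve the layers. Call a pair of walls \emph{bad} if its distance lies in $(0,r]$. By (S1) the common perpendicular of a bad pair avoids high horoballs, so there are finitely many orbits of bad pairs. By Lemma \ref{sep}(c), there is $\Lambda'\lhd\Lambda$ such that no wall of $\Lambda'W$ is adjacent to a wall of $\Lambda'W'$ when $(W,W')$ is bad. Thin all the layers by a factor so divisible that each remaining stack lies in a single $\Lambda'$-orbit. The $\Lambda'$-orbits now divide the remaining walls into finitely many smaller layers, each a union of stacks.

Let $F,F'$ be two of these which contain the members of a bad pair. No wall of $F$ is adjacent to a wall of $F'$. So $F\cup F'$ is a layer, and its stacks are those of $F$ and those of $F'$. In this layer the levels of the two members of a bad pair in $F\times F'$ differ by at most some $d$, since there are finitely many orbits of such pairs. Take a prime $p>2d+1$. Keep the walls of $F$ of level $0$ modulo $p$, and the walls of $F'$ of level $d+1$ modulo $p$. In each of the other small layers keep any residue class of levels. This is a $p$-thinning of everything, and it contains no bad pair from $F\times F'$.

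Do this for each such $(F,F')$, using different primes, and intersect the results. By the Chinese remainder theorem the intersection is a thinning by the product of the primes.

For the last statement, take $\Lambda'$ admissible. For $x\in\Sigma$ the group $\Gamma_x$ preserves a horoball which misses all the walls. So it fixes all the levels that were used.
\end{proof}

Call an arrangement \emph{sparse} if the walls meeting any closed ball of radius $R$ have a common cusp point, and some such ball meets no wall. A sparse arrangement is separated, and each of its cliques has a common cusp point.

\begin{lemma}\label{sparse}
Any finitely many patterns have $\ell$-thinnings, for some $\ell$, whose disjoint union is sparse.
\end{lemma}

\begin{proof}
Taking suitable residue classes of levels, we may assume that no wall meets a given ball. By Lemma \ref{gap} we may assume that the union $\OO$ is $2R$-separated. It remains to destroy the cliques which lie in no $\OO_x$. Call them \emph{accidental}. They have at most $k$ members and form finitely many orbits. Choose $\ell>2^k$ such that any two walls of one stack which lie in an accidental clique are fewer than $\ell$ steps apart.

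Define a law on $\OO_x$ by keeping a uniformly random residue class modulo $\ell$ in each stack, independently. For a finite clique $s$, put $\pi(s)=\ell^{-|s|}$ if $s$ is not accidental and has no two walls in one stack, and put $\pi(s)=0$ otherwise. On an accidental clique $Q$, give the subset $s$ the weight
$$\sum_{s\subset s'\subset Q}(-1)^{|s'\setminus s|}\pi(s').$$
This is zero if $\pi(s)=0$, and at least $\pi(s)(1-2^k/\ell)$ otherwise. By inclusion and exclusion it defines a law in which all of $s$ is kept with probability $\pi(s)$. The law on $\OO_x$ has the same property for any $s\subset\OO_x$ which also lies in an accidental clique or in another $\OO_y$. So the laws are compatible. Any state given by Lemma \ref{select}(i) is an $\ell$-thinning with no accidental clique.
\end{proof}

\begin{lemma}\label{flow}
Suppose that a sparse arrangement contains a pattern with support $\C$. Let $\OO$ consist of the walls of the arrangement and the chambers of that pattern. Then the members of $\OO$ meeting a closed ball of radius $R$ all lie in one $\OO_x$.
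\end{lemma}

\begin{proof}
Choose a point of the ball in each of these members, and a cusp point $x$ common to the walls meeting the ball. Move the chosen points and the centre of the ball towards $x$ at unit speed. The distances between them do not increase, and neither do the distances from the centre to the walls through $x$. Stop when the ball first meets a wall not passing through $x$. Up to that time each chosen point has stayed in its member.

Now choose a cusp point $x'$ common to the enlarged set of walls, and continue towards $x'$. At each stop the set of walls meeting the ball grows. The previous set passes through two cusp points, so it has at most $k$ members. Hence there are only finitely many stops. After the last one, each chosen point traces a ray inside its member, and these rays end at the same cusp point.
\end{proof}

\subsection{Bodies and gluing}

Let $P$ be a separated pattern. A \emph{component} $\Pi$ of $P$ is a class of walls under the equivalence relation generated by adjacency. Its \emph{body} $\hat\Pi$ is the closed $1$-neighbourhood of the convex hull of its walls. Lemma \ref{far}, applied to the $c$-neighbourhoods of the walls, shows that $\hat\Pi$ lies within $\rho$ of those walls. So the bodies are disjoint and locally finite. If $x$ is in the support and $\sigma\subset E_x$ is a cell, then any point over $\sigma$ at height greater than the diameter of $\sigma$ lies on a geodesic joining two walls through $x$. Thus
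\begin{equation}\label{high}
\text{a point over $\sigma$ at height greater than $\operatorname{diam}\sigma$ is interior to a body.}
\end{equation}
In particular the bodies contain a horoball at every point of the support.

A \emph{side} of $P$ is a pair $\beta=(\Pi,C)$, where $\Pi$ is a component and $C$ is a chamber cut out by the walls of $\Pi$ alone. Put
$$F_\beta=C\cap\hat\Pi,\qquad Y_\beta=C\cap\partial\hat\Pi.$$
The convex set $F_\beta$ lies in a unique chamber of $P$, and we say that $\beta$ \emph{lies in} that chamber. The hypersurface $Y_\beta$ is a union of components of $\partial\hat\Pi$; we do not need it to be connected. If $\Lambda$ preserves $P$, the stabilizer $\Lambda_\beta$ is cocompact on $Y_\beta$.

The stabilizer of $\Pi$ in $G$ is discrete, because it permutes a locally finite set of hyperplanes whose normals span at least some $x^\perp$. It contains $\Stab_\Lambda(\Pi)$ with finite index, because $\hat\Pi/\Stab_\Lambda(\Pi)$ has finite positive volume. Hence $\Lambda_\beta$ has finite index in $G_\beta$. The \emph{type} $[\beta]$ of $\beta$ is its $G$-orbit. In the rational vector space with the types as basis, define
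$$\partial P=\sum_{\beta\bmod\Lambda}\frac{[G_\beta:\Lambda_\beta]}{[\Lambda_0:\Lambda]}\,[\beta].$$
This does not depend on $\Lambda$. Since conjugate lattices have equal covolume, $\partial(gP)=\partial P$ for $g\in G$.

We shall glue two kinds of \emph{configuration}. One of the \emph{first kind} is a triple $\mathcal X=(P^+,P^-,\mathcal M)$. Here $P^+$ and $P^-$ are sparse patterns with support $\C$, and $\mathcal M$ is a periodic set of chambers of $P^-$, called \emph{marked}, such that:
\begin{enumerate}
\item[(M1)] the marked chambers are disjoint from one another and from the walls of $P^+$;
\item[(M2)] any point of a marked chamber which lies in a body of $P^+$ is interior to a body of $P^-$, and lies in some $\Hb_x(10)$.
\end{enumerate}
Its boundary is $\partial\mathcal X=\partial P^+-\partial_{\mathcal M}P^-$, where $\partial_{\mathcal M}$ counts only the sides lying in marked chambers.

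One of the \emph{second kind}, for a fixed non-empty reserved set $\Sigma$, is a separated pattern $P^+\subset\W$ with support $\C\setminus\Sigma$ which is invariant under an admissible subgroup. It has no marked chambers, and its boundary is $\partial P^+$.

The next lemma uses the method of gluing equations and finite covers from \cite{Ag}.

\begin{lemma}\label{glue}
Suppose that $\sum a_i\,\partial\mathcal X_i=0$ for a non-empty finite set of configurations and positive rationals $a_i$. Then there is a connected hyperbolic manifold $M$ with holonomy in $G$, each of whose cusps is a copy of $\Hb_e(h_0)/\Gamma$. If all the configurations are of the first kind then $M$ is closed. Otherwise it can be chosen non-compact.
\end{lemma}

\begin{proof}
Consider one configuration, and let $\Lambda$ be a torsion-free admissible group preserving it (with $\Sigma=\emptyset$ for the first kind). Let $C$ be a chamber of $P^+$ and $H=\Stab_\Lambda(C)$. Remove from $C$ the interiors of the bodies of $P^+$. For each marked chamber $C'\subset C$, remove also the part of $C'$ outside the bodies of $P^-$. Call what is left $V_C$.

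By (M1) and (M2), the sets removed at the second step are open, with closures disjoint from one another and from the bodies of $P^+$. So $V_C$ is a manifold with boundary. The boundary consists of the $Y_\beta$, where $\beta$ is a side of $P^+$ lying in $C$ (a \emph{positive} side) or a side of $P^-$ lying in a marked $C'\subset C$ (a \emph{negative} side). Near a positive $Y_\beta$ the manifold $V_C$ is the outside of the body, and near a negative $Y_\beta$ it is the inside. By (\ref{high}), $V_C/H$ is compact apart from the cusps coming from reserved horoballs.

Next we find covers with prescribed boundary. Remove from $C$ high open horoballs at all $x\notin\Sigma$, and let $U$ be the closed convex hull of the remainder. If $C$ reaches such an $x$, then it lies over a compact cell. The remainder then lies under a hemisphere, and so does $U$. It follows that $(U,H)$ is tame. So is each $(F_\beta\cap U,\Lambda_\beta)$, and $F_\beta\cap U$ misses all the $\Hb_x$. Thus the $\Lambda_\beta$ embed as quasiconvex subgroups of the quasiconvex subgroup $\bar H<\bar\Lambda$.

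Taking one $\beta$ from each $H$-orbit, these subgroups form an almost malnormal collection in $\bar H$. Otherwise an element of infinite order would have its axis in the convex images of two different sides. This axis would lift to a geodesic line in $F_\beta\cap F_{\beta'}$, with $\beta\neq\beta'$. If $\beta$ and $\beta'$ have the same sign, this intersection is empty, since they belong to different bodies or to different marked chambers. If they have opposite signs, then by (M2) it lies in the disjoint union of the $\Hb_x(10)$, which contains no line.

We may therefore apply Theorem \ref{special}(c) to $\bar H$. There are finitely many configurations, orbits of chambers and orbits of sides. So we can choose finite index normal subgroups $J_\beta\lhd G_\beta$, with $J_{g\beta}=gJ_\beta g^{-1}$ for $g\in G$, which are deep enough for all these applications at once. For each $C$ we obtain a finite index subgroup $H'\lhd H$ which contains the $\Gamma_x$ of the reserved horoballs in $C$, and has $H'\cap\Lambda_\beta=J_\beta$ for all its sides.

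An $H$-orbit of sides contributes $[H:H'][G_\beta:\Lambda_\beta]/[G_\beta:J_\beta]$ copies of $Y_\beta/J_\beta$ to the boundary of $V_C/H'$. For each orbit of chambers $C$ in $\mathcal X_i$, take
$$\frac{z\,a_i}{[H:H'][\Lambda_0:\Lambda]}$$
copies of $V_C/H'$, where $z$ clears all denominators. The hypothesis says that for each type there are now equally many positive and negative copies of $Y_\beta/J_\beta$. Glue them in pairs, using elements of $G$. Each gluing joins the two sides of $Y_\beta/J_\beta$ in $\HH/J_\beta$. So the result is a manifold without boundary, modelled on $(G,\HH)$. It is compact apart from finitely many copies of $\Hb_e(h_0)/\Gamma$, and is therefore complete and of finite volume.

If a configuration of the second kind occurs, take a component with a cusp. Otherwise take any component. There is one, because a body of a sparse pattern is not all of $\HH$, and its boundary lies in the sets $V_C$.
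\end{proof}

\subsection{Solving the gluing equations}\label{surplussec}

A finite list of patterns, with repetitions allowed, is \emph{balanced of degree $D$} if every cusp point lies in the support of exactly $D$ of them.

\begin{proposition}\label{surplus}
Let $S$ be a pattern, and let $\mathcal A,\mathcal B$ be balanced lists, possibly empty. Suppose that $\mathcal A$ consists of one $G$-translate of each member of $\mathcal B$, together with $r\geq0$ further $G$-translates of $S$. Then there are a non-empty finite set of configurations $\mathcal X_i$ of the first kind, positive rationals $a_i$, and thinnings $S_1,\dots,S_{r'}$ of $S$, such that
$$\sum a_i\,\partial\mathcal X_i=-(\partial S_1+\dots+\partial S_{r'}).$$
Here $r'>0$ if and only if $r>0$.
\end{proposition}

\begin{proof}
\emph{Step 1: a pattern whose density can be varied.} Fix an odd prime $p$ not dividing $\det f$, and let $\Omega$ be the space of isotropic lines in $L\otimes\Q_p$. The closure of $\Lambda_0$ in ${\rm GL}(L\otimes\Z_p)$ is transitive on $\Omega$. Indeed, it contains the $\tau_u$ with $u\in\Z_p^n$, and their analogues with $\xi$ and $\eta$ exchanged. These can be used to make the $\eta$-coordinate of a primitive isotropic vector a unit, and then to move its line to $\eta$. Let $\nu$ be the invariant probability measure on $\Omega$.

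Let $A\subset\Omega$ be the open and closed set of lines which are not congruent to the line $\xi$ modulo $p$. For $x\in A\cap\C$ there are walls $v$ through $x$ with $(v,\xi)\not\equiv0\pmod p$, and their normals span $E_x$. Such a wall passes through no cusp point outside $A$. Taking finitely many orbits of them under the stabilizer of $A$ in $\Lambda_0$, we get a pattern $P_*$ with support $A\cap\C$.

For $g\in G$ choose $\Lambda$ preserving $gP_*$ and $gA$, and let $[g]$ be the list $(\gamma gP_*)_{\gamma\in\Lambda_0/\Lambda}$. By transitivity $[g]$ is balanced, and its degree is $\nu(gA)$ times its length.

Let $t\in G$ fix $\Z^n$ and send $\xi,\eta$ to $p\xi,p^{-1}\eta$. If $x\in A$ is primitive, then some coordinate of $x$ other than its $\xi$-coordinate is a unit at $p$. So for $x\in A\cap\C$ and $m>0$,
\begin{equation}\label{shrink}
t^mx=p^{-j}x',\qquad\text{with $x'$ primitive and $j\geq0$.}
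\end{equation}
The same holds over $\Z_p$ for all $x\in A$, and the $\xi$-coordinate of $x'$ is divisible by $p^m$. A hyperplane section of $\Omega$ has measure zero, so $\nu(t^mA)\to0$ as $m\to\infty$.

\medskip
\emph{Step 2: two lists.} Let $k_1$ bound the number of layers in $P_*$ and in each member of $\mathcal A$ and $\mathcal B$. Put $\kappa=2^{k_1}(k_1+1)$, and fix $b>10\sinh\rho$.

The \emph{width} of a pattern at a point $x$ of its support is the greatest length of a vector in $E_x$ whose component normal to each stack is at most the largest gap in that stack. The cells of an $\ell$-thinning have diameter at most $\ell$ times the width. Let $w\geq1$ bound the widths of $P_*$ and of the members of $\mathcal A$. By (\ref{shrink}), $w$ also bounds the widths of the members of $[t^m]$, for every $m>0$.

Call a pattern \emph{coarse} at a point $x$ of its support if all gaps in its stacks at $x$ exceed $(2b+1)(k_1+1)w$. For any $x\in\C$, the pattern $gP_*$ is coarse at $x$ if $g$ sends $\eta$ to a large enough multiple of $x$. Concatenate such lists $[g]$, one for each $\Lambda_0$-orbit in $\C$. This gives a balanced list $\mathcal D$, of length $m_1$ say, which has a coarse member at every cusp point.

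Now choose $m$ with $\nu(t^mA)<1/(2\kappa m_1)$, and let $m_2$ be the length of $[t^m]$. For a large integer $z$, let $\LL^+$ consist of $\mathcal B$ and $zm_2$ copies of $\mathcal D$. Let $\LL^-$ consist of $\mathcal A$ and $zm_1$ copies of $[t^m]$. Both lists are balanced. Apart from the $r$ translates of $S$ in $\LL^-$, their members can be paired so that partners differ by an element of $G$. The degree of $\LL^-$ is
$$D=\deg\mathcal A+zm_1m_2\,\nu(t^mA)\leq zm_2/\kappa$$
when $z$ is large. So at every cusp point at least $\kappa D$ members of $\LL^+$ are coarse.

\medskip
\emph{Step 3: thinning the lists.} We want the union of the two lists to be sparse, and partners to be thinned in the same way. To achieve both we take two copies $\LL^\pm_1$ and $\LL^\pm_2$, and pair $\LL_1^+$ with $\LL_2^-$ and $\LL_2^+$ with $\LL_1^-$. Apply Lemma \ref{sparse} to $\LL_1^+\cup\LL_1^-$. Carry each thinning over to the partner, and thin the unpaired members of $\LL_2^-$ in any way by the same factor. Then repeat with the indices $1$ and $2$ exchanged. Every member has now been thinned by the same factor $\ell$, and both unions are sparse.

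Finally, replace each member by the $k_1+1$ thinnings given by the residue classes of levels modulo $k_1+1$, treating partners alike. We keep the names $\LL_i^\pm$ for the resulting lists. Let $D^\pm$ be their degrees, so that $D^-=(k_1+1)D$. Put $\Delta=(k_1+1)\ell w$. Then, for $i=1,2$:
\begin{enumerate}
\item[(a)] the walls of $\LL^+_i\cup\LL^-_i$ form a sparse arrangement;
\item[(b)] every cell of every member of $\LL_i^-$ has diameter at most $\Delta$;
\item[(c)] if $\sigma\subset E_x$ has diameter at most $\Delta$, then at least $2^{k_1}D^-$ members of $\LL_i^+$ have $x$ in their support and have no wall through $x$ within $b\Delta$ of $\sigma$.
\end{enumerate}
To see (c), take one of the $\kappa D=2^{k_1}D^-$ members that were coarse at $x$. After thinning by $\ell$ its gaps exceed $(2b+1)\Delta$, so each of its stacks has at most one wall within $b\Delta$ of $\sigma$. It has at most $k_1$ stacks at $x$, so one of its $k_1+1$ replacements has no such wall.

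\medskip
\emph{Step 4: choosing $P^-$.} Fix $i$ and consider the walls of $\LL_i^-$. At $x$, choose uniformly one of the $D^-$ members with $x$ in its support, and keep the walls of that member through $x$. Every clique has a common cusp point. The law induced on a clique keeps its walls from any one member with probability $1/D^-$, and otherwise keeps nothing. This does not depend on the cusp point, so Lemma \ref{select}(i) applies.

Let $P^-$ be a state of the resulting law. It is a sparse pattern with support $\C$, and at each cusp point it agrees with one member of the list. Adjacent walls have a common cusp point. So adjacent walls of the same member are kept or discarded together, and adjacent walls of different members are never both kept. Hence the components of $P^-$ are components of members of the list, and each of these is kept with probability $1/D^-$. Taking expectations,
\begin{equation}\label{minus}
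{\mathbb E}\,\partial P^-=\frac1{D^-}\sum_{P\in\LL_i^-}\partial P.
\end{equation}

\emph{Step 5: choosing $P^+$ and $\mathcal M$.} Fix one of the finitely many states $P^-$. Let $\OO$ consist of the chambers of $P^-$ and the walls of $\LL_i^+$. By Lemma \ref{flow}, $\OO$ is separated and each clique lies in some $\OO_x$. Let $\Lambda<\Lambda_1\cap\Lambda(3)$ preserve all the layers involved. It acts freely on the pairs $(x,\sigma)$ with $\sigma\subset E_x$ a cell of $P^-$. For each such pair choose, equivariantly, a set $I(\sigma)$ of exactly $2^{k_1}D^-$ members as in (c). Divide the cells in $E_x$ into $2^{k_1}$ classes, some possibly empty, according to the parity of their position in each stack. Different cells of one class are disjoint.

Define a law on $\OO_x$ as follows. Choose uniformly one of the $D^+$ members $P$ of $\LL^+_i$ with $x$ in its support, and independently and uniformly one of the classes. Keep the walls of $P$ through $x$. Keep the chamber over $\sigma$ if $\sigma$ is in the chosen class and $P\in I(\sigma)$. Each chamber is kept with probability $D^-/D^+$.

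If $y\neq x$, all members of $\OO_x\cap\OO_y$ contain the geodesic from $x$ to $y$. So the corresponding cells and hyperplanes in $E_x$ have a common point. The law induced on $\OO_x\cap\OO_y$ therefore keeps the walls of a single member, with probability $1/D^+$ for each, or a single chamber, with probability $D^-/D^+$ for each, or nothing. This description is symmetric in $x$ and $y$, so Lemma \ref{select}(i) applies again.

In a state of the resulting law, let $P^+$ be the set of walls and $\mathcal M$ the set of chambers. As in Step 4, $P^+$ is a sparse pattern with support $\C$ made of whole components of members of $\LL_i^+$. We check that $\mathcal X=(P^+,P^-,\mathcal M)$ is a configuration. If a marked chamber met another marked chamber or a wall of $P^+$, both would lie in some $\OO_x$. But there they lie over disjoint subsets of $E_x$. This proves (M1). Now suppose that a point of a marked chamber lies in a body of $P^+$. It is within $\rho$ of a wall of $P^+$, and this wall and the chamber lie in some $\OO_x$. The horizontal distance from the point to the wall is at least $b\Delta$. So the height of the point is at least $b\Delta/\sinh\rho>10\Delta$. By (b) and (\ref{high}) this proves (M2).

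Taking expectations over both choices and using (\ref{minus}),
$${\mathbb E}\,\partial\mathcal X=\frac1{D^+}\sum_{P\in\LL_i^+}\partial P\;-\;\frac{D^-}{D^+}\cdot\frac1{D^-}\sum_{P\in\LL_i^-}\partial P .$$
Add these equations for $i=1,2$ and multiply by $D^+$. Partners cancel. What remains is minus the sum of $\partial P$ over the unpaired members, and these are translates of thinnings of $S$.
\end{proof}

This already gives the second theorem of the introduction.

\begin{closedrepeat}
Let $n\geq 2$ and let $f$ be a quadratic form over $\Q$ of signature $(n+1,1)$. Then $\SO(f;\Q)$ contains the fundamental group of a closed hyperbolic $(n+1)$-manifold.
\end{closedrepeat}

\begin{proof}
If $f$ is anisotropic, take a torsion-free arithmetic subgroup. Otherwise we may assume that $f$ is as in \S2.1. Apply Proposition \ref{surplus} with $\mathcal A$ and $\mathcal B$ empty, and then Lemma \ref{glue}.
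\end{proof}

\subsection{Keeping the cusps of type $B$}\label{mainsec}

We need a pattern which misses some cusps of the prescribed type and reaches all the others.

\begin{lemma}\label{omit}
Let $e\in\C$, and let $\Gamma^a<\Stab_{\Lambda_0}(e)$, $a=1,2,\dots$, be Bieberbach groups such that $\Gamma^a$ is the conjugate of $\Gamma^1$ by a dilation of ratio $a$. For suitable $\Gamma=\Gamma^a$ and $N$, there are a non-empty reserved set $\Sigma$ and a separated pattern $S\subset\W$ with support $\C\setminus\Sigma$, whose layers are invariant under an admissible subgroup.
\end{lemma}

\begin{proof}
By (\ref{transl}), translations at $x$ move a wall $v\in\W_x$ by multiples of $x$. So there is an integer $c_0>0$ such that every \emph{progression} $v+c_0\Z x$, with $x\in\C$ and $v\in\W_x$, lies in $\W$. The image $\mathcal E$ of $\W_e$ in $L/\Z e$ is finite, so there are finitely many progressions at $e$.

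The translations in $\Gamma^a$ move walls of $\W_e$ by multiples of $ae$, and their index in $\Gamma^a$ does not depend on $a$. So the number of $\Gamma^a$-orbits meeting each progression at $e$ tends to infinity with $a$. Choose $\Gamma=\Gamma^a$ so that $\partial\Hb_e(h_0)/\Gamma$ is large, and so that $\W_e$ has a $\Gamma$-invariant labelling by $\{0,\dots,k_0\}$ in which every progression contains every label. Choose $N$ as in \S\ref{sepsec}, divisible by $c_0$, and such that $v+N\Z e\subset\Gamma v$ for all $v\in\W_e$. We also take $N$ large compared with $\mathcal E$, $R$ and the norms of the walls of $\W$.

Let $\V=\Lambda_1\W_e$. Each wall of $\V$ is congruent modulo $N$ to a wall of $\W_e$ of the same norm. The latter is unique up to $N\Z e$, so the labelling extends $\Lambda_1$-invariantly to $\V$. The inner product of two walls of $\V$ is congruent to that of two walls through $e$ with the same norms. Either it is equal to it, and the two walls are adjacent, or it is very large in absolute value. So $\V$ is separated.

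We claim that a progression $v+c_0\Z x$ which lies in $\V$ contains every label. Its image in $L/(\Z e+NL)$ lifts to a sequence in $\mathcal E$. The second differences of this sequence vanish modulo $N$, and so they vanish. Since $\mathcal E$ is finite, the sequence is constant. Thus $c_0x$ is a multiple of $e$ modulo $N$. It has order $N/c_0$, so it generates the same subgroup of $L/NL$ as $c_0e$. The progression is therefore congruent, as a set, to a progression at $e$. This proves the claim.

For a clique $Q\subset\V$, choose a random set $J\subset\{0,\dots,k_0\}$ and keep the walls of $Q$ with label in $J$. If $Q\subset\W_x$ for some $x\in\Lambda_1e$, take $J$ uniform among the sets of even size. Otherwise take it uniform among the sets of odd size. The two rules agree on cliques with at most $k_0$ members. By (S3), a larger clique follows the same rule as any clique containing it. So the laws are compatible, and Lemma \ref{select}(ii) applies with $\Lambda=\Lambda_1$ and reserved set $\Lambda_1e$.

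The empty set has even size, so some state $\mathcal K\subset\V$ is disjoint from $\W_e$. Put
$$\Sigma=\{x\in\Lambda_1e:\ \mathcal K\cap\W_x=\emptyset\}.$$
This is a reserved set containing $e$. Let $x\notin\Sigma$. Then $\mathcal K\cap\V_x$ is given by a non-empty set $J$. By the claim, every progression at $x$ contains a wall which is in $\mathcal K$ or is not in $\V$. Such a wall passes through no point of $\Sigma$.

Take all walls of $\W$ which pass through some cusp point but through no point of $\Sigma$. By (W1) and Lemma \ref{sep}(b), they form a pattern with support $\C\setminus\Sigma$, whose layers are invariant under an admissible subgroup. Lemma \ref{gap} gives the required thinning $S$.
\end{proof}

\begin{lemma}\label{balance}
For any pattern $S$ there are lists $\mathcal A,\mathcal B$ as in Proposition \ref{surplus}, with $r>0$.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the space of rational-valued functions on the finite set $\C/\Lambda_0$, and write $\equiv$ for equality modulo constants. For a pattern $P$, let $\chi(P)\in\mathcal F$ give at $x$ the proportion of the $\Lambda_0$-translates of $P$ whose support contains $x$. Extend $\chi$ linearly to formal combinations of patterns with non-negative rational coefficients.

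Apply Lemma \ref{omit} at any $e\in\C$, with $\Gamma^1$ the translation subgroup of $\Stab_{\Lambda_0}(e)$. This gives a pattern with $\chi=1-\epsilon\,1_{\Lambda_0e}$ for some $\epsilon>0$. Hence every element of $\mathcal F$ is, modulo constants, the value of $\chi$ on a non-negative combination.

For $g\in G$ and $u\in\mathcal F$, let $T_gu(x)$ be the mean of $u(g^{-1}\gamma x)$ over $\gamma\in\Lambda_0$. This is a finite average. The mean of $\chi(g\gamma P)$ over $\gamma\in\Lambda_0$ is $T_g\chi(P)$. Since $G$ is transitive on $\C$, some average $T$ of finitely many $T_g$ is a stochastic matrix with positive entries. So $\mathcal F$ is the direct sum of the constants and the image of $T-1$, and we may write $\chi(S)\equiv Tu-u$.

Choose non-negative combinations $\mathcal U,\mathcal U'$ with $\chi(\mathcal U)\equiv u$ and $\chi(\mathcal U')\equiv-Tu$. Replacing each pattern of $\mathcal U$ by the appropriate average of its $G$-translates gives a combination $\mathcal U''$ with $\chi(\mathcal U'')\equiv Tu$. Then $\chi$ takes constant values on both
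$$S+\mathcal U+\mathcal U'\qquad\text{and}\qquad \mathcal U''+\mathcal U'.$$
Replace each pattern by the average of its $\Lambda_0$-translates, and multiply both combinations by a common denominator. The results are $\mathcal A$ and $\mathcal B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Lemma \ref{omit} to the groups of Lemma \ref{embed}. This gives $\Gamma$, $\Sigma$ and $S$, and an admissible $\Lambda$ preserving the layers of $S$. By Lemma \ref{balance} and Proposition \ref{surplus}, there are configurations of the first kind with
\begin{equation}\label{final}
\sum_i a_i\,\partial\mathcal X_i+\sum_j\partial S_j=0,
\end{equation}
where the $S_j$ are thinnings of $S$ and there is at least one of them. The $S_j$ are invariant under some $\Lambda_2\lhd\Lambda$ of finite index. However, $\Lambda_2$ need not be admissible, so it may unwrap the cusps we wish to keep. We correct this one component of $S$ at a time.

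For each component $\Pi$ of $S$, the pair $(\hat\Pi,\Stab_\Lambda(\Pi))$ is tame and $\hat\Pi$ misses the reserved horoballs. By Lemma \ref{sep}(a) there is an admissible $\Lambda'\lhd\Lambda$ with $\Stab_{\Lambda'}(\Pi)<\Lambda_2$ for all $\Pi$. Let $\Pi_1,\dots,\Pi_d$ represent the $\Lambda'$-orbits of components. For $\gamma\in\Lambda/\Lambda_2$ put
$$S_{j,\gamma}=\bigcup_{l=1}^d\Lambda'\,(\Pi_l\cap\gamma S_j).$$
Its intersection with a component $\delta\Pi_l$, where $\delta\in\Lambda'$, is $\delta\Pi_l\cap\delta\gamma S_j$. Each stack of $S$ lies in one component, so $S_{j,\gamma}$ is a $\Lambda'$-invariant thinning of $S$. It is therefore a configuration of the second kind.

As $\gamma$ runs over $\Lambda/\Lambda_2$, the patterns $S_{j,\gamma}$ and the patterns $\gamma S_j$ have the same intersections with each component of $S$, with the same multiplicities. So the mean of $\partial S_{j,\gamma}$ equals the mean of $\partial(\gamma S_j)$, which is $\partial S_j$. Substitute this into (\ref{final}) and apply Lemma \ref{glue}. We obtain a connected non-compact hyperbolic manifold $M$, all of whose cusps have cross-section similar to $E_\xi/\Gamma$, and so to $B$. If $B$ is oriented then $G$ preserves orientation. In that case $M$ is oriented, and its cusps are identified with $\Hb_\xi(h_0)/\Gamma$ by orientation-preserving isometries.
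\end{proof}

\section{Example}

We illustrate the input of the construction with the Hantzsche--Wendt manifolds of higher dimension \cite{Sz}. Let $n\geq3$ be odd, and let $q$ be the standard form on $\Z^n$, with basis $e_1,\dots,e_n$. For $1\leq i<n$, let $\theta_i$ fix $e_i$ and negate the other basis vectors, and put $u_i=2(e_i+e_{i+1})$. Let $\Gamma^1$ be generated by the translations $4\Z^n$ and the maps $w\mapsto\theta_iw+u_i$. In $\Lambda_0$ these maps become
$$\xi\mapsto\xi,\qquad w\mapsto\theta_iw+(\theta_iw,u_i)\xi,\qquad\eta\mapsto\eta+u_i+4\xi .$$
The group $\Gamma^1$ is torsion-free, and its holonomy consists of all diagonal sign changes of determinant $1$. The holonomy fixes no non-zero exterior form of degree strictly between $0$ and $n$. So $B={\bf E}^n/\Gamma^1$ is an orientable rational homology sphere.

Here we may take $p=3$ in Proposition \ref{surplus}. When $n=3$, the quadric $f=0$ has $40$ points over ${\bf F}_3$, and $13$ of them have vanishing $\xi$-coordinate. So the support of $P_*$ has density $39/40$, while the support of the isometric pattern $tP_*$ has density at most $13/40$. For high powers of $t$, a discrepancy of this kind is what leaves room for the marked chambers.

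Theorem \ref{main} now gives, in every even dimension $n+1\geq4$, an orientable non-compact hyperbolic manifold all of whose cusp cross-sections are rational homology spheres. By \cite[Theorem 1.2]{GM}, the Laplacian on $k$-forms has purely discrete spectrum when the cross-sections have vanishing Betti numbers in degrees $k-1$ and $k$. For these manifolds this is so for all $2\leq k\leq n-1$. The case $n=3$ is the main result of \cite{FKS}.

\end{document}
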